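# GAUSSIAN ONE-STEP ESTIMATION FOR REGRESSION DATA WITH SMALL LEVERAGE

Claude

*Autonomous unpublished manuscript*

This paper asks how small the maximal leverage $h$ of a fixed design must be for every contrast in a nonlinear regression model to be estimated efficiently. A chain of local one-step updates is constructed, whose output is close in total variation to the least-squares estimator of a Gaussian linear model with the same design. Only a constant factor of information is lost. One further step gives an efficient estimator of all contrasts as soon as $h\log n\,(\log\log n)^3\to0$, for logit, probit and other analytic likelihoods. For the usual binary links, no estimator attains even the right rate on certain designs with $h\log n$ bounded. The threshold is therefore $(\log n)^{-1+o(1)}$. The Gaussian approximation is also established for the Cox model with an unspecified baseline hazard.

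## 1. Introduction

Many models for binary, count and lifetime data postulate independent responses

$$Y_i\sim P_{\eta_i},\qquad \eta_i=\mathbf x_i^T\theta,\qquad i=1,\dots,n,\tag{1.1}$$

where $\{P_\eta\}$ is a known family and the design $\mathbf X=(\mathbf x_1,\dots,\mathbf x_n)^T$ is a fixed $n\times p$ matrix of rank $p$. We take $\Theta=\{\theta:\max_i|\eta_i|\le B\}$ with $B$ fixed, and assume no sparsity. For least squares, Huber [17] showed that asymptotic normality of all contrasts $\nu^T\theta$ is governed by the single condition

$$h=\max_i\mathbf x_i^T(\mathbf X^T\mathbf X)^{-1}\mathbf x_i\to0 .$$

For a nonlinear model, the corresponding condition has remained unknown. The obstacle is the incidental parameter problem of Neyman and Scott [23]: small biases in the fitted $\eta_i$ add up in a contrast.

The question has been studied in several forms. The classical theory of the maximum likelihood estimator requires roughly $p^2=o(n)$ [14, 24]. Lin et al. [21] showed that the jackknife relaxes this to roughly $p^{3/2}=o(n)$. Larger dimensions have been reached under special structure, such as Gaussian covariates [26], Gaussian shift models [18] or smooth functionals of the mean of identically distributed observations [5]. Asymptotic equivalence with Gaussian experiments is known when the regression function is sufficiently smooth [11].

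In panels with $N$ units and $T$ periods, the leading bias is removed in [9, 12]. Bonhomme, Jochmans and Weidner [2] allow $N=o(T^q)$ for any fixed $q$, given sufficiently accurate preliminary estimators. For paired comparisons on a general graph, the likelihood bounds of Chen [6] and of Han, Luo and Xu [13] contain a remainder besides the effective resistance, and the latter authors suggest that debiasing may be needed. We know of no published result that covers arbitrary fixed designs whose leverage decays more slowly than every power of $n$.

In this paper we show that the critical leverage is $1/\log n$, up to a factor $(\log\log n)^3$. The main step is a randomized statistic whose law is nearly $N\{\theta,C_0(\mathbf X^T\mathbf X)^{-1}\}$, with $C_0$ a constant. Any procedure for the Gaussian linear model can then be applied to data from (1.1).

The construction shares two features with the local partial-likelihood method of Fan, Lin and Zhou [8], whose one-step form our local update follows. The first, which they adapt from [4], is to replace a global fit by a chain of local one-step estimators, each started from the output of its predecessor. The second is to form the partial likelihood within a small part of the sample, where the unknown baseline cancels. We use the second for the Cox model. Their chain runs along a grid and needs an accurate starting value. No such value is available here, so we design each step to preserve an exact Gaussian law and prove that the chain forgets its start.

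Three limitations should be stated. We do not know whether the factor $(\log\log n)^3$ can be removed. For the Cox model we obtain the optimal order of variance but not the optimal constant. Finally, the constants are very large, so the results describe what is possible and are not a practical recipe.

Section 2 constructs the Gaussian estimator. Efficiency and the lower bound are treated in Section 3, and lifetime data in Section 4. Section 5 gives examples. Conditions and proofs are collected in Appendices A and B.

## 2. Gaussian estimation

By a change of parameter, assume that $\mathbf X^T\mathbf X=\mathbf I$. Under Condition A.1 in Appendix A, each response can be reduced to a Bernoulli variable $D_i$ with mean $\mu(\eta_i)$. Here $\mu$ is analytic, $0<\mu<1$ and $\mu'>0$ on $[-B,B]$.

### 2.1. Local one-step estimator

Consider one index $\eta$, one variable $D$ and a normal estimator $G$ of $\eta$. A damped Newton step adds to $G$ a small multiple of $\{D-\mu(G)\}/\mu'(G)$. This reduces the variance, but it creates bias and destroys normality. Both defects can be repaired exactly, at a cost much smaller than the gain. By *precision* we mean inverse variance.

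**PROPOSITION 1.** *There are constants $\gamma\in(0,1)$, $a_*\ge2$ and $C$, depending only on $\mu$ and $B$, such that for each $a\ge a_*$ there is a randomized rule of the following form. It first draws a number $b\ge0$, whose law does not depend on $\eta$. It then observes, independently, $D$, $G\sim N\{\eta,1/(a-\gamma)\}$ and a standard Brownian motion with drift $\eta$ on $[0,b]$. For every $|\eta|\le B$ its output $g$ has exactly the law $N(\eta,1/a)$. Moreover,*

$$Eb\le\gamma/100,\qquad E(b;\,b>at)\le C\exp\{-t/(C\log^3t)\}\quad(t\ge4).\tag{2.1}$$

Thus one binary observation yields precision $\gamma$ and uses up at most $\gamma/100$ on average. The rule is related to Bernoulli factories [22], to sample amplification [1] and to the rejection kernels of [3].

### 2.2. The chain of updates

The state of the chain is a continuous path $W:[0,\infty)\to\mathbb R^p$. Put $\tau=4a_*h$, and let $\mathbb P_\theta$ be the law of Brownian motion with drift $\theta$ and covariance $\tau^{-1}\mathbf I$ per unit time. The initial path is simulated from $\mathbb P_0$.

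An update uses a vector $\mathbf z$ with $|\mathbf z|^2\le4h$ and a Bernoulli variable $D$ with mean $\mu(\mathbf z^T\theta)$. Put $a=\tau/|\mathbf z|^2\ge a_*$. Under $\mathbb P_\theta$, a piece of length $l$ of the scalar path $\mathbf z^TW$ carries precision $al$ about $\mathbf z^T\theta$.

1. Replace $W$ on $[0,1]$ by a fresh Brownian bridge with the same endpoints. If $\mathbf z=0$, stop.
2. Draw $b$ as in Proposition 1, and $y$ uniformly on $[1,2]$. Put $u=\gamma/a$ and $\Delta=b/a$. Remove from $\mathbf z^TW$ its increments on $[0,1-u]$ and on $[y,y+\Delta]$. These supply $G$ and the extra Brownian motion. Compute $g$.
3. Let the new $\mathbf z^TW$ be a Brownian bridge from $0$ to $g$ on $[0,1]$, followed by the unused increments in their original order. Keep the component of $W$ orthogonal to $\mathbf z$.

The bridges have the variances prescribed by $\mathbb P_\theta$, which do not involve $\theta$.

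Suppose that $W\sim\mathbb P_\theta$ and $|\mathbf z^T\theta|\le B$. The unused increments then form a Brownian motion independent of $g$, so *the update preserves $\mathbb P_\theta$*. Since it inserts more than it removes on average, the wrongly centered initial increments are pushed toward later times.

We apply the update to $\lfloor n/8\rfloor$ pairs $(\mathbf x_i,D_i)$, drawn at random without replacement. The estimator is $Z=W(s_*)/s_*$, where $s_*=c_*/h$ and $c_*$ is a small constant.

### 2.3. Normality in total variation

**THEOREM 1.** *Under Condition A.1, there are positive constants $c$, $C$ and $C_0$, depending only on the family and $B$, such that for every design with $h\le c$,*

$$\sup_{\theta\in\Theta}\big\|\mathcal L_\theta(Z)-N\{\theta,C_0(\mathbf X^T\mathbf X)^{-1}\}\big\|_{\rm TV}\le Cn^2\exp\Big\{-\frac{c}{h\log^3(1/h)}\Big\}.\tag{2.2}$$

Write

$$\rho_n=h\log n\,(\log\log n)^3,\qquad n\ge16.$$

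When $\rho_n$ is below a small constant, the right side of (2.2) is at most $1/n$. The following consequence is immediate.

**COROLLARY 1.** *Let $\rho_n$ be sufficiently small. Take any decision problem on any subset of $\Theta$, with loss in $[0,1]$. Every risk function attainable in the model $N(\mathbf X\theta,C_0\mathbf I_n)$ is attainable in (1.1) to within $1/n$.*

## 3. Issues related to efficiency

### 3.1. Efficient one-step estimator

Let $\ell(y,\eta)$ be the score and $w(\eta)$ the Fisher information of $P_\eta$. The information bound for $\nu^T\theta$ is $\nu^T\Sigma(\theta)\nu$, where

$$\Sigma(\theta)=\Big\{\sum_iw(\eta_i)\mathbf x_i\mathbf x_i^T\Big\}^{-1}.$$

Place each observation in a pilot sample $\mathcal P$ independently with probability $\delta=\rho_n^{1/4}$. If

$$\tfrac12\delta\,\mathbf I\preceq\sum_{i\in\mathcal P}\mathbf x_i\mathbf x_i^T\preceq2\delta\,\mathbf I\tag{3.1}$$

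fails, set $\hat\theta=0$ and $\hat\Sigma=\mathbf I$. Otherwise compute $Z$ from $\mathcal P$, and add normal noise to raise its nominal covariance to $\sigma^2\mathbf I/2$, where $\sigma^2=4C_0/\delta$. Adding and subtracting one further $N(0,\sigma^2\mathbf I/2)$ vector gives $\vartheta_1$ and $\vartheta_2$. Up to the error in Theorem 1, these are independent $N(\theta,\sigma^2\mathbf I)$ vectors.

Let $[x]_K$ denote $x$ truncated to $[-K,K]$. Let $v_i=\sigma^2|\mathbf x_i|^2$, let $N$ be standard normal, and take $r$ from Condition A.2. Following Stefanski [25], define the corrected score

$$\ell_i(y,g)=E\,\mathrm{Re}\,\ell\big(y,\,[g]_{B+r}+\sqrt{-1}\,[\sqrt{v_i}N]_r\big).$$

With $\hat w_i=w([\mathbf x_i^T\vartheta_1]_B)$, put

$$\hat\Sigma=\Big(\sum_{i\notin\mathcal P}\hat w_i\mathbf x_i\mathbf x_i^T\Big)^{-1},\qquad \theta^\circ=\vartheta_2+\hat\Sigma\sum_{i\notin\mathcal P}\mathbf x_i\,\ell_i(Y_i,\mathbf x_i^T\vartheta_2).$$

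Set $\hat\theta=\theta^\circ$ if $|\mathbf X\theta^\circ|\le n^2$, and $\hat\theta=0$ otherwise.

**THEOREM 2.** *Suppose that Conditions A.1 and A.2 hold and $\rho_n\to0$. Then, uniformly in $\theta\in\Theta$ and $\nu\ne0$,*

$$\frac{E\{\nu^T(\hat\theta-\theta)\}^2}{\nu^T\Sigma(\theta)\nu}\to1\qquad\text{and}\qquad\frac{\nu^T(\hat\theta-\theta)}{(\nu^T\hat\Sigma\nu)^{1/2}}\xrightarrow{\mathcal L}N(0,1).$$

### 3.2. Necessity of the logarithm

Huber's condition $h\to0$ does not suffice, whatever estimator is used.

**THEOREM 3.** *Let $Y_i$ be binary with mean $\mu(\eta_i)$, where $\mu$ is as in Section 2. Suppose that $\mu^{-1}$ is not the restriction of an entire function. Then there are designs with $n\to\infty$ and $h\log n$ bounded, and contrasts $\nu$, such that*

$$\liminf\ \inf_{\hat\psi}\ \sup_{\theta\in\Theta}P_\theta\big[|\hat\psi-\nu^T\theta|\ge n^{1/5}\{\nu^T\Sigma(\theta)\nu\}^{1/2}\big]\ge\tfrac12,$$

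*where the infimum is over all randomized estimators.*

The hypothesis holds for the logit, probit and complementary log-log links, because their inverses are unbounded on $(0,1)$. On these designs, no statistic can approach the normal law in (2.2) with a fixed $C_0$.

## 4. Lifetime data with an unspecified baseline

Let the failure time $T_i$ have hazard $\lambda_0(t)\exp(\mathbf x_i^T\theta)$, with $\theta\in\Theta$. The censoring times $C_i$ may have different unknown laws, and all the $T_i$ and $C_i$ are independent. Center the design so that $\sum_i\mathbf x_i=0$. In this section $h$ is the maximal leverage of the rows $(1,\mathbf x_i^T)$.

We localize the partial likelihood to risk sets of size two, as for matched pairs [15]. Call a pair $(i,j)$ *informative* if the earlier of its two observed times is a failure. Given this event, the probability that $i$ is the one who fails is

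$$\frac{\exp(\mathbf x_i^T\theta)}{\exp(\mathbf x_i^T\theta)+\exp(\mathbf x_j^T\theta)}.\tag{4.1}$$

Both $\lambda_0$ and the censoring laws have cancelled.

Draw $\lfloor n/16\rfloor$ disjoint pairs at random and run the chain of Section 2.2. Use the logistic link on $[-2B,2B]$, with $\mathbf z=\mathbf x_i-\mathbf x_j$ for informative pairs and $\mathbf z=0$ for the others.

**THEOREM 4.** *Under Condition A.3, the output $Z$ satisfies (2.2) for $h\le c$, uniformly over the baseline hazard and the censoring laws. The constants depend only on $B$ and on the constant in that condition.*

Even when $\lambda_0$ is known, the Fisher information is at most $\mathbf X^T\mathbf X$. Hence $Z$ gives confidence intervals of optimal order for every contrast.

## 5. Examples

**EXAMPLE 1 (Balanced designs).** If $h=O(p/n)$, Theorem 2 applies whenever $p=o[n/\{\log n(\log\log n)^3\}]$. The designs in Theorem 3 are balanced and have $p\asymp n/\log n$.

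**EXAMPLE 2 (Two-way fixed effects).** Consider an $N\times T$ probit or logit panel with unit effects, time effects and fixed covariates. Then $h\le N^{-1}+T^{-1}+h'$, where $h'$ is the leverage of the doubly centered covariates. If $h'=O(N^{-1}+T^{-1})$, all contrasts are estimated efficiently once $\min(N,T)\gg\log n(\log\log n)^3$, where $n=NT$.

**EXAMPLE 3 (Paired comparisons).** Take the Bradley–Terry or Thurstone model on a connected multigraph with $n$ edges and one comparison per edge. Fix one score at zero. Only the score differences along edges need to be bounded.

Let $R_{jk}$ be the effective resistance between items $j$ and $k$. Then $h$ is the largest $R_{jk}$ over the edges. If $\rho_n\to0$, Theorem 2 gives an efficient estimate of every score difference. By Theorem 1 and a union bound, $Z$ estimates all differences simultaneously to within $C(R_{jk}\log n)^{1/2}$, with probability $1-O(1/n)$. No spectral gap is assumed.

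## APPENDIX A: PROOFS

### A.1. Notation and conditions

The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $B$ and the quantities in the conditions. We keep $\mathbf X^T\mathbf X=\mathbf I$, so that $|\theta|^2\le B^2n$ and $h\ge1/n$.

**CONDITION A.**

1. There is a statistic $d(Y)\in[0,1]$ whose mean under $P_\eta$ is analytic near $[-B,B]$ and has a positive derivative on $[-B,B]$.
2. For some $r>0$, the score $\ell(y,\cdot)$ extends holomorphically to a neighborhood of the rectangle $\{|\mathrm{Re}\,\eta|\le B+2r,\ |\mathrm{Im}\,\eta|\le2r\}$. Its maximal modulus $M(y)$ on the rectangle satisfies $\sup_{|\eta|\le B}E_\eta M(Y)^3<\infty$. On $[-B,B]$ we have $E_\eta\ell(Y,\eta)=0$, and $w(\eta)=E_\eta\ell(Y,\eta)^2=-E_\eta\ell'(Y,\eta)$ is positive and Lipschitz.
3. For some $t_0$ and a given $c'>0$, we have $\int_0^{t_0}\lambda_0\ge c'$ and $P(C_i\ge t_0)\ge c'$ for all $i$.

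Under Condition A.1, we draw $D_i$ with conditional success probability $\{1+2d(Y_i)\}/4$. Conditions A.1 and A.2 hold for binary regression with any analytic link satisfying $0<\mu<1$ and $\mu'>0$. They also hold for Poisson regression, and for exponential lifetimes with a common censoring time.

We use two known results.

**LEMMA A.1** (Föllmer [10]; see also [19]). *Let $\xi$ be a continuous process in $\mathbb R^p$ whose law on each interval $[0,s]$ has finite relative entropy $H(s)$ with respect to Wiener measure. Then there is a drift $\beta$, adapted to $\xi$, such that $\xi-\int\beta$ is a Brownian motion and $H(s)=\frac12E\int_0^s|\beta|^2$. Conversely, in any filtration, a Brownian motion plus an adapted drift $\beta$ has relative entropy at most $\frac12E\int_0^s|\beta|^2$ on $[0,s]$.*

**LEMMA A.2** (Tropp [27]). *Let $A_i$ be independent $p\times p$ matrices with $0\preceq A_i\preceq h\mathbf I$ and $\sum_iEA_i=q\mathbf I$. Then $\frac12q\mathbf I\preceq\sum_iA_i\preceq2q\mathbf I$ with probability at least $1-2p\,e^{-q/(8h)}$.*

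### A.2. Proof of main results

For a random path $W$, let $H(s)$ be the relative entropy of its law on $[0,s]$ with respect to $\mathbb P_\theta$. Apply Lemma A.1 to $\xi(s)=\sqrt\tau\{W(s)-s\theta\}$, and put

$$k(t)=\tfrac12E|\beta_t|^2,\qquad k_{\mathbf z}(t)=\tfrac12E(\mathbf z^T\beta_t)^2/|\mathbf z|^2 .$$

Reading entropy off the drift in this way follows Lehec [19].

Let $S=1/h$ and $\lambda=c_1/\log^3S$. If $c_1$ is small enough, then $\lambda\le1$ and

$$E(be^{\lambda b/a};\,b\le aS)\le\gamma/50\qquad\text{for all }a\ge a_*.\tag{A.1}$$

To see this, split the range $j_0<b/a\le S$ into unit intervals. By (2.1), this range contributes at most $C\sum_{j\ge j_0}\exp\{-j/(2C\log^3j)\}$, which is below $\gamma/200$ for a large fixed $j_0$. The range $b/a\le j_0$ contributes at most $e^{\lambda j_0}\gamma/100$.

Let $\pi$ be the measure on $[1,\infty)$ with an atom $\lambda$ at $1$ and density $\lambda e^{-\lambda(s-1)}$. Its tail $\omega(t)=\pi[t,\infty)$ equals $1+\lambda$ for $t\le1$ and $e^{-\lambda(t-1)}$ for $t>1$. Define

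$$\Phi=\int H(s)\,\pi(ds)=\int_0^\infty\omega(t)k(t)\,dt .$$

Step 1 of the update preserves $\mathbb P_\theta$, so it does not increase $H(s)$ for any $s\ge1$. In the next lemma, $H$, $k$, $k_{\mathbf z}$ and $\Phi$ refer to the path after step 1. Primes refer to the path after step 3.

**LEMMA A.3.** *Let $D$ be independent of $W$, with $\mathbf z\neq0$ and $|\mathbf z^T\theta|\le B$. Then $H'(s)\le EH(s+1+\Delta)$ for $s\ge1$, and*

$$\Phi'\le\Phi-\frac{\lambda u}{4}\int_0^\infty\omega k_{\mathbf z}+E\Big\{\int H(s+1+\Delta)\,\pi(ds);\ \Delta>S\Big\}.$$

**PROOF.** Given $(b,y)$, let $\phi(t)$ be the new position of the increment of $\mathbf z^TW$ at time $t$, with $\phi(t)=0$ for removed increments. Thus

$$\phi(t)=t+u\quad(1-u<t<y),\qquad \phi(t)=t+u-\Delta\quad(t>y+\Delta).$$

For $s\ge1$, the new path on $[0,s]$ uses only two parts of $W$. These are the orthogonal component on $[0,s]$ and the increments of $\mathbf z^TW$ on $\{t:\phi(t)\le s\}$. Setting the drift to zero on all other increments leaves these parts unchanged. The second half of Lemma A.1 therefore bounds their relative entropy.

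Since the update preserves $\mathbb P_\theta$, data processing and joint convexity give

$$H'(s)\le\int_0^s(k-k_{\mathbf z})+\int_0^\infty P\{\phi(t)\le s\}\,k_{\mathbf z}(t)\,dt .$$

The first claim follows, because $\phi(t)\le s$ implies $t\le s+1+\Delta$. Integrating against $\pi$ gives

$$\Phi'-\Phi\le\int_0^\infty E\{\omega(\phi(t))-\omega(t)\}\,k_{\mathbf z}(t)\,dt.\tag{A.2}$$

*The range $t\le1$.* The difference in braces is zero for $t\le1-u$ and at most $-\lambda$ on $(1-u,1]$.

After step 1, $\xi$ is a Brownian bridge on $[0,1]$ given $\xi(1)$. Hence $\beta_t$ is the conditional expectation of $\{\xi(1)-\xi(t)\}/(1-t)$ given the past. This ratio is a martingale in the filtration enlarged by $\xi(1)$, so $\beta$ is a martingale on $[0,1)$. It follows that $k_{\mathbf z}$ is nondecreasing there. This range therefore contributes at most

$$-\lambda u\int_0^1k_{\mathbf z}\le-\tfrac12\lambda u\int_0^1\omega k_{\mathbf z}.$$

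*The range $t>1$.* We have $\omega(t+u)-\omega(t)\le-\frac12\lambda u\,\omega(t)$. It remains to bound $\omega(\phi(t))-\omega(t+u)$. Fix $\Delta$.

The increment at $t$ is removed with probability at most $\min(\Delta,1)$, and only if $t\le2+\Delta$. In that case the difference is at most

$$\lambda(3+\Delta)\le\lambda(3+\Delta)e^{\lambda(1+\Delta)}\omega(t).$$

If the increment is not removed, the difference is at most $(e^{\lambda\Delta}-1)\omega(t)$. Since $\min(\Delta,1)(3+\Delta)\le4\Delta$, the average over $y$ is at most $12\lambda\Delta e^{\lambda\Delta}\omega(t)$.

By (A.1), the event $\Delta\le S$ thus contributes at most $\frac14\lambda u\,\omega(t)$. On the event $\Delta>S$, use $\int\omega(\phi(t))k(t)\,dt\le\int H(s+1+\Delta)\,\pi(ds)$. Substituting these bounds in (A.2) completes the proof. □

**LEMMA A.4.** *Let $(\mathcal H_j)_{j\le m}$ be a filtration with $m\le n$. Let $\mathbf z_j$ be $\mathcal H_j$-measurable, with $|\mathbf z_j|^2\le4h$ and $|\mathbf z_j^T\theta|\le B$. Given $\mathcal H_m$, let the $D_j$ with $\mathbf z_j\ne0$ be independent Bernoulli variables with means $\mu(\mathbf z_j^T\theta)$. Suppose that there are decreasing events $\mathcal G_j\in\mathcal H_j$ and a constant $c_0>0$ such that*

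$$E(\mathbf z_j\mathbf z_j^T\mid\mathcal H_{j-1})\succeq(c_0/m)\mathbf I\qquad\text{on }\mathcal G_{j-1}.$$

*Then, for a suitable $c_*$, the output of the chain satisfies (2.2) with $P(\mathcal G_m^c)$ added to the right side.*

**PROOF.** Let $H_j$ and $\Phi_j$ refer to the conditional law of the path after $j$ updates, given $\mathcal H_m$. They depend only on $\mathbf z_1,\dots,\mathbf z_j$.

Initially $H_0(s)=s\tau|\theta|^2/2\le Cns$, so $\Phi_0\le Cn/\lambda\le Cn^2$. Since $E\Delta\le1$, the first claim of Lemma A.3 gives by induction

$$H_j(s)\le Cn(s+2j)\qquad(s\ge1).$$

By (2.1), the last term in Lemma A.3 is then at most $\epsilon=Cn^2\exp\{-S/(C\log^3S)\}$.

Now $uk_{\mathbf z}(t)=\gamma E(\mathbf z^T\beta_t)^2/(2\tau)$, and the drift $\beta$ after step 1 does not depend on $\mathbf z$. Averaging over $\mathbf z_j$, we obtain on $\mathcal G_{j-1}$

$$E(\Phi_j\mid\mathcal H_{j-1})\le\Big(1-\frac{\lambda\gamma c_0}{4\tau m}\Big)\Phi_{j-1}+\epsilon .$$

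The factor is nonnegative because $c_0/m\le4h\le\tau$. Iterating, and taking $c_*$ small enough, we get

$$E(\Phi_m;\mathcal G_m)\le Cn^2e^{-c\lambda/h}+n\epsilon\le Cn^3e^{-2c_*\lambda/h}.$$

Since $H_m(s_*)\le e^{\lambda s_*}\Phi_m$, we have $E\{H_m(s_*);\mathcal G_m\}\le Cn^3e^{-c_*\lambda/h}$. Under $\mathbb P_\theta$, the vector $W(s_*)/s_*$ is $N(\theta,C_0\mathbf I)$ with $C_0=1/(4a_*c_*)$. The inequalities of Pinsker and Jensen finish the proof. □

**PROOF OF THEOREM 1.** Let $m=\lfloor n/8\rfloor$, and let $\mathcal H_j$ be generated by the first $j$ indices drawn. Put $\mathcal G_j=\{\sum_{l\le j}\mathbf z_l\mathbf z_l^T\preceq\mathbf I/2\}$. On $\mathcal G_{j-1}$ the unused rows have Gram matrix at least $\mathbf I/2$, so

$$E(\mathbf z_j\mathbf z_j^T\mid\mathcal H_{j-1})\succeq\mathbf I/(2n).$$

Generate the random order by independent uniform marks. Except with probability $e^{-cn}$, the first $m$ indices have marks below $1/4$. Lemma A.2 with $q=1/4$ then gives $P(\mathcal G_m^c)\le Cne^{-c/h}$. Apply Lemma A.4. □

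**PROOF OF THEOREM 2.** We have

$$\delta/h=\rho_n^{-3/4}\log n(\log\log n)^3,\qquad \delta^3/h=\rho_n^{-1/4}\log n(\log\log n)^3.$$

Call a probability *negligible* if it is $O(n^{-A})$ for every $A$. By Lemma A.2, the failure of (3.1) is negligible. Under (3.1) the pilot design has leverage at most $2h/\delta$, so the error in Theorem 1 is negligible too.

Normalize $\nu^T\Sigma(\theta)\nu=1$. Then $|\nu|\le C$, and the squared error is always at most $Cn^4$. We may therefore assume that $\vartheta_1$ and $\vartheta_2$ are exactly $N(\theta,\sigma^2\mathbf I)$, independent of each other and of $(\mathcal P,(Y_i)_{i\notin\mathcal P})$.

The event $\max_i|\mathbf x_i^T(\vartheta_1-\theta)|>\delta$ has probability at most $2ne^{-c\delta^3/h}$, which is negligible. From now on, condition on a value of $(\mathcal P,\vartheta_1)$ outside these exceptional events. All sums are over $i\notin\mathcal P$.

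Put $w_i=w(\eta_i)$ and $u_i=\mathbf x_i^T\hat\Sigma\nu$. Then $|\hat w_i-w_i|\le C\delta$, and $\hat\Sigma$ lies between $(1\pm C\delta)\Sigma(\theta)$. Consequently

$$\sum w_iu_i^2=1+O(\delta),\qquad\max|u_i|\le C\sqrt h,\qquad\nu=\sum\hat w_iu_i\mathbf x_i .$$

With $G_i=\mathbf x_i^T\vartheta_2$, write $\nu^T(\theta^\circ-\theta)=\sum u_i\ell(Y_i,\eta_i)+R_n$, where

$$R_n=\nu^T(\vartheta_2-\theta)+\sum u_i\{\ell_i(Y_i,G_i)-\ell(Y_i,\eta_i)\}.$$

The leading sum has mean zero and variance $1+O(\delta)$. Its third absolute moments add up to $O(\sqrt h)$, so it is asymptotically standard normal. We show that $ER_n^2\to0$.

The complex variable $\zeta=G_i-\eta_i+\sqrt{-1}\sqrt{v_i}N$ is rotation invariant, and no truncation occurs when $|\zeta|\le r$. The mean value property gives

$$|E\ell_i(y,G_i)-\ell(y,\eta_i)|\le2M(y)P(|\zeta|>r)=2M(y)e^{-r^2/(2v_i)}.$$

Hence $E(R_n\mid Y)$ has $L_2$-norm at most $C\sqrt n\,e^{-c\delta/h}$, which tends to zero.

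Next, $\ell_i(y,\cdot)$ is Lipschitz. By Cauchy's estimates, for almost every $g$,

$$|\ell_i'(y,g)-\ell'(y,\eta_i)|\le CM(y)(|g-\eta_i|+\sqrt{v_i}).$$

The gradient of $R_n$ in $\vartheta_2$ is

$$\sum u_i\{w_i+\ell'(Y_i,\eta_i)\}\mathbf x_i+\sum u_i\{\hat w_i-w_i+\ell_i'(Y_i,G_i)-\ell'(Y_i,\eta_i)\}\mathbf x_i .$$

The first sum has independent centered terms, so its mean square is at most $Ch$. Since $\mathbf X^T$ is a contraction, the second has mean square at most $C(\delta^2+\sigma^2h)$. The Gaussian Poincaré inequality now gives

$$E\,\mathrm{var}(R_n\mid Y)\le C\sigma^2(\delta^2+\sigma^2h)\le C(\delta+h/\delta^2)\to0.$$

This proves both claims for $\theta^\circ$.

Summing over an orthonormal basis gives $E|\theta^\circ-\theta|^2\le Cp$. The final truncation therefore occurs with probability $O(n^{-3})$, and on that event the squared error of $\hat\theta=0$ is $O(n)$. The variables $\{\nu^T(\theta^\circ-\theta)\}^2$ are uniformly integrable, since their means converge to that of their limit law. Both claims thus hold for $\hat\theta$. □

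**PROOF OF THEOREM 3.** We use the standard method of matching moments [20]. Let $E_k$ be the error of best uniform approximation to $\mu^{-1}$ on $\mu([-B,B])$ by polynomials of degree $k$.

By Bernstein's theorem [7], $E_k^{1/k}\to0$ only if $\mu^{-1}$ extends to an entire function. So for some $A>0$ we have $E_k\ge e^{-Ak}$ for infinitely many $k$. By duality, there are two probability measures on this interval that have the same first $k$ moments and whose integrals of $\mu^{-1}$ differ by $2E_k$.

Take $p=\lceil e^{4Ak}\rceil$ groups of $k$ observations, with index $\theta_j$ in group $j$. Then $n=pk$ and $h=1/k$, so $h\log n$ is bounded. Let $\nu^T\theta=\sum_j\theta_j$, for which $\nu^T\Sigma(\theta)\nu\le Cp$.

Draw the $\mu(\theta_j)$ independently from one of the two measures. The marginal law of the data is the same in both cases. The two prior means of $\nu^T\theta$ differ by at least $2p^{3/4}$, while its prior variances are at most $B^2p$. Under one of the priors, any estimator therefore errs by at least $p^{3/4}/2$ with probability at least $\frac12-o(1)$. Finally, $p^{1/4}/n^{1/5}\to\infty$. □

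**PROOF OF THEOREM 4.** The vectors $\tilde{\mathbf x}_i=(n^{-1/2},\mathbf x_i^T)^T$ have Gram matrix $\mathbf I$. Let $\mathcal H_j$ record the first $j$ pairs and which of them are informative. Let $\mathcal G_j$ be the event that the $\tilde{\mathbf x}_i$ used in these pairs have Gram matrix at most $\mathbf I/2$. As in the proof of Theorem 1, $P(\mathcal G_m^c)\le Cne^{-c/h}$.

On $\mathcal G_{j-1}$, the average of $\{\nu^T(\mathbf x_i-\mathbf x_l)\}^2$ over unused pairs is at least

$$\frac2n\min_t\sum_{i\text{ unused}}(\nu^T\mathbf x_i-t)^2\ge\frac1n\min_t\sum_{i=1}^n(\nu^T\mathbf x_i-t)^2=\frac{|\nu|^2}{n}.$$

By Condition A.3, every pair is informative with probability at least $c$.

Under proportional hazards, the identity of the first to fail in a pair is independent of the time of that failure. It is also independent of the censoring times. This gives (4.1), independently across disjoint pairs. Lemma A.4 now applies with $2B$ in place of $B$. □

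## APPENDIX B: PROOF OF PROPOSITION 1

The rule is a mixture of a *main move*, which is almost correct, and a rare *correction move*, which makes the law exact.

Write $v=1/a$, $v_0=1/(a-\gamma)$ and $d=g-\eta$. Let $\varphi_v$ be the $N(0,v)$ density. Choose $r\in(0,1/2]$ such that $\mu$ is analytic, $0<\mu<1$ and $\mu'>0$ on $J=[-B-r,B+r]$. Let $\bar\mu$ be a smooth function on $\mathbb R$ with positive derivative that equals $\mu$ on $J$. Put $R=4B+8$.

**(a) Choice of constants.** For $\eta\in J$ and $|g|\le R+1$, define

$$s(\eta,g)=\frac{\bar\mu(g)-\bar\mu(\eta)}{\bar\mu'(g)(g-\eta)},\qquad s(\eta,\eta)=1.$$

Let $s_0\in(0,1]$ be the minimum of $s$, and put

$$\varepsilon=s_0/40000,\qquad L=600/s_0,\qquad w_0=1-s_0/2-4\varepsilon .$$

Choose $d_0>0$ such that $s\ge1-\varepsilon$ when $|d|\le d_0$. Define

$$\Psi(x)=\frac{2e^{-x/4}\{\cosh\sqrt{Lx}-1\}}{Lx},\qquad\Psi_N(d)=\frac1N\sum_{j=1}^N\Psi(2^jd^2).$$

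Then $\Psi(0)=1$, $\Psi(x)\le1+C\min(x,1/x)$ and $\Psi(x)\le C/x$. Summing geometric series gives

$$\Psi_N\le1+4C/N,\qquad\Psi_N(d)\le C/(Nd^2).$$

Fix $N$ so large that $\Psi_N\le1+\varepsilon$ everywhere and $\Psi_N(d)\le\varepsilon$ for $|d|\ge d_0$. Treating $|d|\le d_0$ and $|d|>d_0$ separately, we find that

$$F(\eta,g):=s(\eta,g)-s_0/2-w_0\Psi_N(d)\ge2\varepsilon,\qquad F(\eta,\eta)=4\varepsilon.\tag{B.1}$$

A small $\kappa>0$ will be fixed in (c). Put

$$\gamma=\kappa s_0,\qquad\pi_j=\frac{2^{3/2}\kappa w_0}{NL2^j},\qquad\pi_0=1-\sum_{j=1}^N\pi_j .$$

The threshold $a_*$ is chosen last.

**(b) The main move.** Draw $j\in\{0,\dots,N\}$ with probabilities $\pi_j$. If $|G|>R$, output a uniform variable on $[-1,1]$. Otherwise proceed as follows.

- If $j=0$, output the one-step estimator $G+v_0\xi_D(G)$, where $\xi_y(x)=\kappa\{y-\bar\mu(x)\}/\bar\mu'(x)$.
- If $j\ge1$, use extra precision $2^j$ to observe $X\sim N(\eta,2^{-j})$. With probability $\exp\{-2^j(X-G)^2/2\}$, output $G\pm v_0\sqrt{L2^j}$ with a random sign. Otherwise output $G$.

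In the second case, the probability of a jump given $G$ is $2^{-1/2}\exp\{-2^j(G-\eta)^2/4\}$. The Newton step contracts too strongly near $\eta$. These kernel-weighted jumps cancel the excess there without thickening the tails.

**(c) Density of the main move.** Write this density as $Q(\eta,g)\varphi_v(d)$. We use the identity

$$\varphi_{v_0}(d-v_0\xi)/\varphi_v(d)=\sqrt{1-\gamma v}\,\exp(\gamma d^2/2+\xi d-v_0\xi^2/2).\tag{B.2}$$

For large $a$, the maps $x\mapsto x+v_0\xi_y(x)$ are diffeomorphisms of $[-R-2,R+2]$ onto their images, and they depend smoothly on $v$.

The uniform output contributes $P_\eta(|G|>R)/\{2\varphi_v(d)\}$ to $Q$ when $|g|\le1$. For complex $\eta$ with $|\mathrm{Re}\,\eta|\le B+1$ and $|\mathrm{Im}\,\eta|\le1$, the modulus of this term is at most

$$C\exp\big[(a-\gamma)\{1-(3B+7)^2\}/2+a(B+2)^2/2\big]=O(e^{-ca}).$$

Also $Q=0$ for $|g|>R+1$. It follows that $Q(\cdot,g)$ is holomorphic and bounded on a fixed complex neighborhood of $J$, uniformly in $g$ and $a$.

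For $|g|\le R-1$, (B.2) gives $Q=Q_0+vQ_1+O(e^{-ca})$. Here $Q_1$ is holomorphic in $\eta$, bounded and Lipschitz in $g$, all uniformly in $a$. The leading term is

$$Q_0=e^{\gamma d^2/2}\Big[\pi_0\big\{\mu(\eta)e^{\xi_1(g)d}+(1-\mu(\eta))e^{\xi_0(g)d}\big\}+1-\pi_0+\kappa w_0d^2\Psi_N(d)\Big].$$

For $R-1<|g|\le R+1$ and $\eta\in J$, some nonnegative terms are missing, so $Q\le Q_0+O(v)$.

The expression in braces equals $1-\kappa s(\eta,g)d^2+O(\kappa^2d^2)$. Therefore

$$1-Q_0=d^2\beta(\eta,g),\qquad\beta=\kappa\{F+O(\kappa)\},$$

with $\beta$ smooth. By (B.1), we can fix $\kappa$ so small that $\pi_0>0$, $\gamma<1$ and

$$\beta\ge\kappa\varepsilon,\qquad\beta(\eta,\eta)\le\alpha:=5\kappa\varepsilon .$$

Put $V=1-Q$. Since $\int V\varphi_v(d)\,dg=0$, we obtain $Q_1(\eta,\eta)=\beta(\eta,\eta)+O(\sqrt v)$. Hence, for $|g|\le R-1$,

$$V=d^2\beta(\eta,g)-v\beta(\eta,\eta)+O(v|d|+v^{3/2}).$$

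For $|g|>R-1$, we have $|d|\ge1$, and $V$ is bounded below by a positive constant once $a$ is large.

Write $d_*=\min(|d|,1)$. We conclude that for $\eta\in J$, all real $g$ and large $a$,

$$cd_*^2-2\alpha v\le V\le\alpha d_*^2+Cd_*^3+\alpha v,\tag{B.3}$$

$$|V|+|\partial_\eta V|\le C(d_*+v),\qquad|\partial_\eta^2V|\le2\alpha+C(d_*+v).\tag{B.4}$$

**(d) A nonnegative unbiased estimator of $V+5\alpha v$.** Let $M_k=k!\log^{3k/2}(k+2)$.

By [16], Theorem 1.3.5, a decreasing summable sequence $(l_j)$ admits a smooth probability density on $[0,\sum l_j]$ whose $k$th derivative is bounded by $2^k/(l_0\cdots l_k)$. Take $l_j=c/\{(j+1)\log^{3/2}(j+2)\}$, and convolve this density with the indicator of an interval. This gives a function $0\le\chi_0\le1$, supported in $J$ and equal to $1$ on $[-B,B]$, with $|\chi_0^{(k)}|\le C^{k+1}M_k$.

Put $\chi=\chi_0^4$, so that $|\chi'|+|\chi''|\le C\sqrt\chi$. Define $f(x,g)=\chi(x)V(x,g)$ for $x\in J$, and $f=0$ elsewhere.

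Since $\binom kjM_jM_{k-j}\le M_k$, Leibniz's rule and Cauchy's estimates give $|\partial_x^kf|\le C^{k+1}M_k$. Put $\psi(\omega)=|\omega|/\log^{3/2}(e+|\omega|)$. Integrating by parts $k$ times, with $k$ a small multiple of $\psi(\omega)$, shows that the Fourier transform in $x$ satisfies

$$|\hat f(\omega,g)|\le C\exp\{-2c_2\psi(\omega)\}\tag{B.5}$$

for some $c_2>0$, uniformly in $g$ and $a$.

Define

$$K_0(x,g)=f(x,g)-\tfrac v2\,\partial_x^2f(x,g)+5\alpha v .$$

Now let $d_*=\min(|g-x|,1)$. By (B.4), $\frac v2|\partial_x^2f|\le\alpha v+Cv(\sqrt\chi\,d_*+v)$. Combine this with (B.3) and with $c\chi d_*^2-Cv\sqrt\chi\,d_*\ge-Cv^2$. This gives

$$2\alpha v-Cv^2\le K_0\le7\alpha v+\alpha d_*^2+C(d_*^3+vd_*+v^2).\tag{B.6}$$

If $X\sim N(\eta,v)$, Fourier inversion gives

$$f(\eta,g)+5\alpha v-EK_0(X,g)=\frac1{2\pi}\int\hat f(\omega,g)\,m_v(\omega)\,e^{i\omega\eta}\,d\omega,$$

where

$$m_v(\omega)=1-(1+v\omega^2/2)e^{-v\omega^2/2}\in[0,v^2\omega^4/8].$$

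To estimate this remainder, draw $\Omega$ from the density $p_0\propto e^{-c_2\psi}$, and put

$$T=c_2^{-1}(1+|\Omega|)\log^{3/2}(e+|\Omega|).$$

Observe $X'\sim N(\eta,1/T)$, and let

$$K_1(g)=\mathrm{Re}\,\frac{\hat f(\Omega,g)\,m_v(\Omega)\exp\{i\Omega X'+\Omega^2/(2T)\}}{2\pi p_0(\Omega)}.$$

This is unbiased for the remainder. Since $\Omega^2/(2T)\le c_2\psi(\Omega)/2$, (B.5) gives $|K_1|\le Cv^2$. Thus, for large $a$ and $|\eta|\le B$,

$$K_0+K_1\ge0,\qquad E\{K_0(X,g)+K_1(g)\}=V(\eta,g)+5\alpha v.\tag{B.7}$$

The definition of $T$ also gives

$$P(T>t)\le C\exp\{-t/(C\log^3t)\}\qquad(t\ge4).\tag{B.8}$$

**(e) The correction move.** Put $\delta_0=10\alpha v$. Use the main move with probability $1-\delta_0$.

Otherwise draw $\Omega$, and use extra precision $3a+T$ to observe three independent variables: $G_1\sim N(\eta,v/2)$, $G_2\sim N(\eta,v)$ and $X'$. Consider the function

$$g\mapsto\frac{1-\delta_0}{\delta_0}\,\varphi_{v/2}(g-G_1)\,\{K_0(2G_1-g,g)+K_1(g)\}.\tag{B.9}$$

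It is nonnegative by (B.7). Under the weight $\varphi_{v/2}(g-G_1)$, the difference $g-(2G_1-g)$ is $N(0,2v)$. So by (B.6), the integral of (B.9) is at most

$$\{9\alpha v+O(v^{3/2})\}/\delta_0\le1$$

for large $a$, whatever the observations. Draw the output from this subprobability density, and with the remaining probability output $G_2$.

Substituting $x=2G_1-g$ gives

$$\varphi_{v/2}(G_1-\eta)\,\varphi_{v/2}(g-G_1)\,dG_1=\varphi_v(d)\,\varphi_v(x-\eta)\,dx .$$

By (B.7), the expectation of (B.9) is therefore $\delta_0^{-1}(1-\delta_0)\varphi_v(d)(V+5\alpha v)$. Because $\int V\varphi_v(d)\,dg=0$, the correction move has density

$$\varphi_v(d)\{1+\delta_0^{-1}(1-\delta_0)V\}.$$

The mixture of the two moves has density

$$\varphi_v(d)\{(1-\delta_0)Q+\delta_0+(1-\delta_0)(1-Q)\}=\varphi_v(d),$$

as required.

The choice of move, the label $j$ and the frequency $\Omega$ are drawn in advance, and they determine $b$. For large $a$,

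$$Eb\le\sum_{j\ge1}\pi_j2^j+\delta_0(3a+ET)\le\frac{3\kappa}{L}+31\alpha\le\frac{\kappa s_0}{100}=\frac{\gamma}{100}.$$

Finally, let $a\ge2^N$ and $t\ge4$. The event $b>at$ can occur only in the correction move, so

$$E(b;\,b>at)\le10\alpha\,E(3+T;\,T>t-3).$$

Together with (B.8), this proves (2.1). □
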